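\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=1.2cm}
\def\E{\mathbb{E}}
\def\H{\mathbb{H}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\<{\langle}
\def\>{\rangle}
\def\0{\mathbf{0}}
\def\Trel{T_{\mathrm{rel}}}
\def\tb{\tau_{\mathrm{B}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\conv}{conv}
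\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Universality for kinetically constrained models]{Universality for kinetically constrained models\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A kinetically constrained model on $\Z^d$ is the reversible, stochastic counterpart of a monotone cellular automaton. Given a finite family $\U$ of finite subsets of $\Z^d\setminus\{\0\}$, the state of a site $x$ is resampled at rate one, to `infected' with probability $p$, provided that $x+X$ is infected for some $X\in\U$.

We classify these models in every dimension. There are $d+2$ universality classes: as $p\to0$, the relaxation time and the mean infection time are $p^{-\Theta(1)}$, or $p^{-\Theta(\log(1/p))}$, or an $(r-1)$-fold exponential of $p^{-\Theta(1)}$ where $2\leq r\leq d$ is the resistance of $\U$, or infinite. This proves a conjecture of Balister, Bollob\'as, Morris and Smith. For $r=d\geq3$ we also determine the exponent of $p$, and find that the energy barriers which can double it in the plane have no effect on it.
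\end{abstract}

\maketitle

\section{Introduction}

Kinetically constrained models were introduced by Fredrickson and Andersen~\cite{FA} to describe the slowing down of a liquid near its glass transition. Their equilibrium is a product measure, so all of their behaviour comes from a local constraint that tells a site when it may change state. If sites are allowed to change state in one direction only, the same constraint defines a bootstrap percolation process, a type of cellular automaton going back to Chalupa, Leath and Reich~\cite{CLR}. We refer to~\cite{HT} for an account of both subjects.

For bootstrap percolation there is now a general theory. It was begun by Bollob\'as, Smith and Uzzell~\cite{BSU}, who divided all two-dimensional models into three classes, and it was completed in the plane in~\cite{BBPS,BDMS}. The classification in higher dimensions, which was asked for in~\cite{BSU}, was achieved by Balister, Bollob\'as, Morris and Smith~\cite{BBMSsub,BBMSup,BBMS}. They showed that the time taken to infect the origin is a tower of exponentials, whose height is given by an integer that they called the resistance.

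A kinetically constrained model can be much slower than its bootstrap process, because it must pay for every infected site that it keeps. In two dimensions the resulting `energy barriers' are well understood, through the work of Hartarsky, Mar\^ech\'e, Martinelli, Morris and Toninelli~\cite{MMT,MaMT,HMaT,HMT,HMa,Har}. In three or more dimensions, matching bounds have been known only for particular models, notably the East model~\cite{CFM} and the Fredrickson--Andersen models~\cite{CMRT,MT,HMT3}. It was conjectured in~\cite[Section~1.1]{BBMS} that for critical models the lower bound coming from bootstrap percolation is always a tower of the correct height. We have two aims:
\begin{itemize}
\item to prove this conjecture, as part of a classification of all kinetically constrained models on $\Z^d$;
\item to find the exponent at the top of the tower for every model in the slowest critical class.
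\end{itemize}

\begin{definition}
An \emph{update family} $\U$ is a finite collection of finite non-empty subsets of $\Z^d\setminus\{\0\}$, called \emph{rules}. A \emph{configuration} is a set $\omega\subset\Z^d$ of infected sites; the other sites are healthy. Put $c_x(\omega)=1$ if $x+X\subset\omega$ for some $X\in\U$, and $c_x(\omega)=0$ otherwise.

In the \emph{kinetically constrained model}, every site has a Poisson clock of rate one. If the clock at $x$ rings while $c_x=1$, then $x$ is made infected with probability $p$ and healthy otherwise. In the \emph{bootstrap process}, time is discrete, every site with $c_x=1$ becomes infected at the next step, and no site ever heals.
\end{definition}

Both processes start from a $p$-random set $A$, whose law we denote by $\mu$. Let $\tau$ and $\tb$ be the first times at which they infect the origin. The \emph{relaxation time} $\Trel\in(0,\infty]$ is the inverse spectral gap of the kinetically constrained model, that is, the least constant such that
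\[
\Var(\varphi)\leq\Trel\sum_{x\in\Z^d}\mu\big(c_x\Var_x(\varphi)\big)
\]
for all local functions $\varphi$. Here $\Var_x$ is the variance with respect to the state of $x$.

\subsection{The classification of update families}

For $u\in\R^d$ let $\H_u:=\{x\in\Z^d:\<x,u\><0\}$. A vector $u\neq\0$ is \emph{stable} if no rule is contained in $\H_u$. The family \emph{induced} in direction $u$ is
\[
\U_u:=\big\{X\cap u^\perp \,:\, X\in\U \text{ and } \<x,u\>\leq0 \text{ for all } x\in X\big\}.
\]
It describes growth along the boundary of an infected half-space. Induced families may contain the empty rule, and $\U_u$ does so exactly when $u$ is unstable.

\begin{definition}\label{de:r}
A family has \emph{resistance} $0$ if it contains the empty rule. For $r\geq1$, it has resistance at most $r$ if there is a vector $e\neq\0$ such that $\U_u$ has resistance at most $r-1$ whenever $\<u,e\>>0$. We write $r(\U)$ for the least such $r$, and $r(\U)=\infty$ if there is none.
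\end{definition}

This is the resistance of~\cite{BBMS}, with $\infty$ in place of $d+1$ (see Remark~\ref{re:r}). An update family is \emph{supercritical} if $r(\U)=1$, \emph{critical} if $2\leq r(\U)\leq d$, and \emph{subcritical} if $r(\U)=\infty$. Following~\cite{MMT,Ma}, a supercritical family is \emph{unrooted} if its stable vectors lie in a proper subspace of $\R^d$, and \emph{rooted} otherwise.

\subsection{Results}

We write $\exp_{(k)}$ for the $k$-fold iterated exponential. Implicit constants depend only on $\U$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $\U$ be a $d$-dimensional update family, and let $T$ denote either $\Trel$ or $\E[\tau]$. Then, as $p\to0$:
\begin{enumerate}
\item if $\U$ is supercritical and unrooted, then $T=p^{-\Theta(1)}$;
\item if $\U$ is supercritical and rooted, then $T=p^{-\Theta(\log(1/p))}$;
\item if $\U$ is critical with resistance $r$, then $T=\exp_{(r-1)}\big(p^{-\Theta(1)}\big)$;
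\item if $\U$ is subcritical, then $T=\infty$ for all sufficiently small $p$.
\end{enumerate}
In the first three cases the same bounds hold for $\tau$ with high probability.
\end{theorem}

The heart of the theorem is the upper bound in (iii), which is the conjecture from~\cite{BBMS}. The lower bound in (iii) is due to~\cite{BBMS}, and (iv) is immediate from~\cite{BBMSsub,HS}. Parts (i) and (ii) were proved in the plane in~\cite{MMT,MaMT}, and the combinatorial reason for the lower bound in (ii) was found in all dimensions by Mar\^ech\'e~\cite{Ma}.

One should not expect a formula for the exponent in (iii) in general: according to a result announced in~\cite{BBMS}, the corresponding exponent for the bootstrap process is uncomputable when $r<d$. In the remaining case we determine it. It is a positive integer $\alpha(\U)$, the \emph{difficulty} of $\U$, given by Definition~\ref{de:alpha}.

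\begin{theorem}\label{th:exponent}
Let $d\geq3$, let $\U$ be a $d$-dimensional update family with resistance $d$ and difficulty $\alpha$, and let $T$ denote either $\Trel$ or $\E[\tau]$. Then
\[
T=\exp_{(d-1)}\big(p^{-\alpha+o(1)}\big)
\]
as $p\to0$. The same holds with high probability for $\tau$ and for $\tb$.
\end{theorem}

The statement is false for $d=2$. There the exponent of the kinetically constrained model is twice that of the bootstrap process whenever there are infinitely many stable directions~\cite{MMT,HMaT}. Theorem~\ref{th:exponent} shows that this splitting of the class $r=d$ occurs only in the plane.

Our upper bounds rest on a structural fact about monotone automata: the origin can be infected inside a tube whose width is one exponential smaller than the bound on its length. Given $e\in\Z^d\setminus\{\0\}$, let $\TT(w,h)$ be the set of sites within distance $w$ of the segment $[-he,\0]$.

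\begin{theorem}\label{th:tube}
Let $\U$ be critical with resistance $r$, and fix $K\geq1$. Then there are $e\in\Z^d\setminus\{\0\}$ and lengths
\[
1/p\leq w\leq\exp_{(r-2)}\big(p^{-O(1)}\big)\qquad\text{and}\qquad w\leq h\leq \exp(w)
\]
such that, for small $p$, the bootstrap process confined to $\TT(w,h)$ infects the origin with probability at least $1-h^{-K}$.
\end{theorem}

We use no results from~\cite{BBMSup,BBMS} about critical or supercritical families. Sections~\ref{se:lower} and~\ref{se:tube} therefore also give a short proof of the theorem of those papers that $\tb=\exp_{(r-1)}(p^{-\Theta(1)})$.

\subsection{Organization of the paper}

Section~\ref{se:sketch} describes the method and fixes notation, and Section~\ref{se:induced} collects basic facts about induced families. The lower bound for critical families is proved in Section~\ref{se:lower}. We prove Theorem~\ref{th:tube} in Section~\ref{se:tube} and deduce the upper bound for critical families in Section~\ref{se:upper}; these two sections are independent of Section~\ref{se:lower}. Theorem~\ref{th:main} is completed in Section~\ref{se:super}, and Theorem~\ref{th:exponent} is proved in Section~\ref{se:top}. Section~\ref{se:open} contains open problems.

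\section{Some ideas from the proofs}\label{se:sketch}

\subsection{Lower bounds}

As in~\cite{BBMS}, we study growth assisted by a union of half-spaces, whose normals form a chain in a tree of stable directions, and our droplets are a version of the `icebergs' of~\cite{BDMS,BBMS}. Two changes make the argument short and precise enough for Theorem~\ref{th:exponent}. First, all droplets of a given type are homothetic to one polytope, so that their sizes are subadditive. Second, we delete from $A$ every site near which growth is atypical, and apply a covering algorithm in the style of~\cite{AL,BSU} to the deleted sites only.

\subsection{Upper bounds}

Suppose that a site is infected whenever a half-space next to it is infected out to distance $\ell$. We construct a zonotope of diameter $O(\ell)$ which, from each boundary point, looks like a half-space as far as the induced family can tell. As the zonotope is pushed forwards, it infects each site that it meets. Its faces do the work of the quasi-stable directions of~\cite{BSU}, but they depend on $\ell$, and for this reason edges and corners need no separate treatment. A droplet that only moves forwards eventually gets stuck, so, as in~\cite{vEH,BSU}, we also make it widen. We do this by induction on the dimension.

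Anything that can be infected in a tube of width $w$ and length $h$ can be infected reversibly with only $O(w^{d-1}\log h)$ extra infections at a time. This follows from a bisection argument of the kind used for reversible computation~\cite{Ben} and for the East model~\cite{CDG,CMRT}. An inequality of Martinelli and Toninelli~\cite{MT} then converts this bound on the energy barrier into a bound on $\Trel$.

\subsection{Notation and two standard facts}

Throughout, $p$ is sufficiently small and constants do not depend on $p$. Distances are measured in the supremum norm, $Q_n:=[-n,n]^d\cap\Z^d$, and $R$ is a positive integer such that every rule lies in $Q_R$. For a subspace $W$, we write $\diam_W(S)$ for the largest distance from $x-y$ to $W$ with $x,y\in S$; the case $W=\{\0\}$ is $\diam(S)$. A set $V\subset W$ \emph{positively spans} $W$ if every non-zero vector of $W$ has positive inner product with some element of $V$.

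The \emph{closure} $[B]$ is the set of sites eventually infected by the bootstrap process started from $B$, and $B$ is \emph{closed} if $[B]=B$. In the process \emph{in $\Lambda$}, only sites of $\Lambda$ may become infected.

A \emph{legal path} is a finite sequence of configurations in which consecutive terms are equal or differ at a single site $x$ with $c_x=1$. A legal path remains legal if it is reversed, or if a fixed set is added to all of its terms.

We shall use the standard inequality (see~\cite[Section~2.2]{MMT})
\begin{equation}\label{eq:taurel}
\E[\tau]\leq\Trel/p.
\end{equation}
By~\eqref{eq:taurel} and Markov's inequality, it is enough to bound $\Trel$ from above and $\tau$ from below with high probability, except in Theorem~\ref{th:main}(i), where the factor $p$ matters. The second fact is a form of~\cite[Lemma~4.3]{MT}.

\begin{lemma}\label{le:speed}
If $t(p)\to\infty$ and $\tb\geq t$ with high probability, then $\tau=\Omega(t)$ with high probability. Moreover, $\tau=\infty$ almost surely on the event $\tb=\infty$.
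\end{lemma}

\begin{proof}
If a site $y$ has bootstrap infection time at least $j\geq1$, then each set $y+X$ with $X\in\U$ contains a site with bootstrap infection time at least $j-1$. So if $\tb\geq t$ and $\tau\leq s$, then there is a sequence of $t$ sites, ending at $\0$ and with steps in $Q_R$, whose clocks ring in order by time $s$. This has probability at most $(|Q_R|s)^t/t!$.
\end{proof}

\section{The structure of induced families}\label{se:induced}

Partition $\R^d$ into \emph{cells} according to the signs of $\<x,u\>$, where $x$ ranges over the elements of the rules. There are finitely many cells, each is a rational cone, and $\U_u$ depends only on the cell of $u$. Also,
\begin{equation}\label{eq:iterate}
(\U_u)_v=\U_{u+\eta v}\qquad\text{for all sufficiently small }\eta>0.
\end{equation}
When a vector $e$ has been fixed, we call $u$ and $\U_u$ \emph{forward} if $\<u,e\>>0$.

\begin{lemma}\label{le:r}
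Suppose that the rules of $\U$ lie in a subspace $W$, and let $r=r(\U)$.
\begin{enumerate}
\item If $1\leq r<\infty$, then $r\leq\dim W$. Every vector $e$ that witnesses resistance at most $r$ lies in $W$, and some such vector lies in $\Z^d$.
\item If $2\leq r\leq\infty$, then $W$ is positively spanned by finitely many vectors $v$ with $r(\U_v)\geq r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $e\notin W$, then some forward $u$ is orthogonal to $W$, and $\U_u=\U$, a contradiction. Hence the rules of each forward family lie in a proper subspace of $W$, and $r\leq\dim W$ by induction on $r$. The witnesses are the non-zero vectors $e$ such that $\<u,e\>\leq0$ on every cell with $r(\U_u)\geq r$. These inequalities define a rational polyhedral cone, which therefore contains a non-zero lattice point.

(ii) There are finitely many induced families, so for each non-zero $e\in W$ some forward $v$ has $r(\U_v)\geq r-1$. Projecting $v$ to $W$ does not change $\U_v$. Finitely many such $v$ suffice by compactness.
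\end{proof}

\begin{remark}\label{re:r}
By~\eqref{eq:iterate}, the stable directions of $\U_u$ in $u^\perp$ form a copy of the stable directions of $\U$ on a small sphere around $u$. By Lemma~\ref{le:r}(i), it does not matter whether $r(\U_u)$ is computed in $\R^d$ or in $u^\perp$. So Definition~\ref{de:r} is the recursion of~\cite[Section~2]{BBMS}, where infinite resistance in dimension $k$ is recorded as $k+1$. In particular, our three classes are the usual ones.
\end{remark}

The rest of this section is needed only for Theorem~\ref{th:exponent}. A \emph{flag} of length $k$, where $0\leq k\leq d-1$, is a sequence $f=(v_1,\dots,v_k)$ of orthonormal vectors. It is \emph{full} if $k=d-1$. It orders the sites lexicographically by $(\<x,v_1\>,\dots,\<x,v_k\>)$, with ties. Let $\H_f$ be the set of sites strictly below $\0$, let $W_f:=\{v_1,\dots,v_k\}^\perp$, and let $\bar\H_f:=\H_f\cup(W_f\cap\Z^d)$. Put
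\[
\U_f:=(\cdots(\U_{v_1})\cdots)_{v_k}=\big\{X\cap W_f \,:\, X\in\U,\ X\subset\bar\H_f\big\}.
\]

Suppose that $r(\U)=d$. We call $f$ \emph{tight} if $r(\U_g)=\dim W_g$ for every initial segment $g$ of $f$, including $f$ itself. By Lemma~\ref{le:r}(i), each such $W_g$ is spanned by elements of rules. So there are finitely many tight flags, and their vectors are multiples of lattice vectors. If $f$ is tight, then $\H_f$ is closed, because it contains no rule. If $f$ is also non-empty, then $\bar\H_f$ is a translate of $\H_f$. (Translates of sets of sites are always by lattice vectors.) The next definition extends the planar one of~\cite{BDMS}.

\begin{definition}\label{de:alpha}
If $f$ is tight and full, let $\alpha(f)$ be the least size of a set $Z\subset\Z^d$ such that $[\H_f\cup Z]\setminus\H_f$ is infinite. If $f$ is tight and not full, let
\[
\alpha(f):=\min_{e\in W_f\setminus\{\0\}}\ \max\big\{\alpha(f,v) \,:\, v\in W_f \text{ is a unit vector and } \<v,e\>>0\big\}.
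\]
Here, if the flag $(f,v)$ is not tight, then $\alpha(f,v)$ is $\infty$ when $r(\U_{(f,v)})=\infty$, and $0$ otherwise. The \emph{difficulty} $\alpha(\U)$ is the value of $\alpha$ on the empty flag.
\end{definition}

For tight $f$, the number $\alpha(f)$ is a positive integer. For full flags this holds because $\H_f$ is closed and $\U_f$ has a rule in an open half-line of $W_f$. For the others it follows by induction from the two parts of Lemma~\ref{le:r}.

\section{The lower bound for critical families}\label{se:lower}

In this section $\U$ is critical with resistance $r$. We prove the lower bound of Theorem~\ref{th:main}(iii) in a form that we can sharpen in Section~\ref{se:top}.

\subsection{Spanned sets and chains}

Call two sites adjacent if they are at distance at most $R$. Connectivity will always refer to this graph.

\begin{definition}
Let $H$ be closed. A finite non-empty connected set $S$, disjoint from $H$, is \emph{spanned by $B$ over $H$} if the process in $S$ started from $H\cup(B\cap S)$ infects all of $S$.
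\end{definition}

This property depends only on $B\cap S$ and $H\cap(S+Q_R)$, and it implies that $B\cap S\neq\emptyset$. The following lemma is essentially that of Aizenman and Lebowitz~\cite{AL}.

\begin{lemma}\label{le:AL}
Every finite subset of a component of $[H\cup B]\setminus H$ lies in a set spanned by $B$ over $H$. If $t\geq2R$ and a spanned set $S$ has $\diam_W(S)>t$, then some spanned $S'\subset S$ has $t<\diam_W(S')\leq3t$.
\end{lemma}

\begin{proof}
Consider a finite list of sites outside $H$, each of which lies in $B$ or is infected by a rule from $H$ and the earlier sites. Every component of every initial segment of the list is spanned. Each finite connected subset of $[H\cup B]\setminus H$ appears in such a list, which gives the first claim. For the second, list the sites of $S$ in this way. Adding one site joins components with $\diam_W\leq t$ into a component with $\diam_W\leq2t+2R$.
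\end{proof}

\begin{definition}
A \emph{chain} is a sequence $(u_1,\dots,u_k)$ of $k\geq0$ stable vectors of $\ell_1$-norm one such that $\H_{u_i}\cap Q_R\subset\H_{u_{i+1}}$ for $i<k$. We set $u_0:=\0$. A \emph{base} of the chain is a set $H_1\cup\dots\cup H_k$, where $H_i=\{x\in\Z^d:\<x,u_i\><b_i\}$ and $b_i\in\R$.

A \emph{system of walls} for the chain consists of finite sets $V_0,\dots,V_k$ such that each $V_i\cup\{-u_i\}$ positively spans $\R^d$, and $(u_1,\dots,u_i,v)$ is a chain for each $v\in V_i$. These chains are the \emph{walls}.
\end{definition}

Every base $H$ is closed: if $x\notin H$ and $x+X\subset H$, then each element of $X$ lies in some $\H_{u_i}$, so $X\subset\H_{u_k}$.

If $v$ ranges over a finite set that positively spans $u_i^\perp$, then the vectors $u_i+\eta v$ and $-u_i$ positively span $\R^d$. Moreover, $\H_{u_i}\cap Q_R\subset\H_{u_i+\eta v}$ for small $\eta>0$. So whenever $r(\U_{u_i})\geq2$, Lemma~\ref{le:r}(ii) and~\eqref{eq:iterate} give a suitable set $V_i$, consisting of normalized vectors $u_i+\eta v$, such that
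\begin{equation}\label{eq:walls}
r(\U_{v'})\geq r(\U_{u_i})-1\qquad\text{for all }v'\in V_i.
\end{equation}

\subsection{The covering lemma}

\begin{lemma}\label{le:cover}
Fix a chain $(u_1,\dots,u_k)$ and a system of walls. Let $t\geq2R$, and let $A'\subset\Z^d$ satisfy the following conditions:
\begin{enumerate}
\item every set spanned by $A'$ over a base of the chain has diameter at most $t$;
\item if $S$ is spanned by $A'$ over a base of a wall $(u_1,\dots,u_i,v)$, then $\<x-y,v\>\leq t$ for all $x,y\in S$.
\end{enumerate}
Let $B$ be a union of $m$ translates of $Q_t$. Then every set spanned by $A'\cup B$ over a base of the chain has diameter $O((m+1)t)$, where the constant depends only on the chain and its walls.
\end{lemma}

\begin{proof}
Let $H=H_1\cup\dots\cup H_k$ be the base, and put $F_i:=[H_1\cup\dots\cup H_i\cup A']$. The polytope
\[
P_i:=\big\{x\in\R^d \,:\, \<x,v\>\leq1\text{ for all }v\in V_i\cup\{-u_i\}\big\}
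\]
is bounded and contains $[-1,1]^d$. Choose $\gamma\geq1$ with $P_i\subset\gamma P_j$ for all $i,j$. A \emph{droplet} of type $i$ and size $s$ is a set $D=z+sP_i$, which is required to meet $H_i$ if $i\geq1$. Write $D^{(l)}:=z+(s+lt)P_i$, so that $D^{(l+1)}$ contains the $t$-neighbourhood of $D^{(l)}$.

Cover $B$ by $m$ droplets of type $0$ and size $t$, and perform the following operations for as long as possible.
\begin{itemize}
\item If $D$ has type $i$ and size $s$, and $D^{(5)}$ meets $H_j$ for some $j>i$, replace $D$ by a droplet of type $j$ and size $\gamma(s+5t)$ containing $D^{(5)}$.
\item If $D_1,D_2$ have types $i\leq j$ and sizes $s_1,s_2$, and $D_1^{(5)}$ meets $D_2^{(5)}$, replace them by one droplet of type $j$ containing both of these sets. Its size is $s_1+s_2+10t$ if $i=j$, and $\gamma(s_1+5t)+s_2+5t$ otherwise.
\end{itemize}
The second operation is possible because two homothets $P',P''$ of $P_j$ with a common point $y$ both lie in the homothet $P'+P''-y$. Each operation decreases $\sum(k+1-\mathrm{type})$ and increases $\sum\gamma^{-\mathrm{type}}\cdot\mathrm{size}$ by at most $10t$. So we stop after at most $(k+1)m$ operations, with droplets of size $O(mt)$ that cover $B$.

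We claim that each final droplet $D=z+sP_i$ satisfies
\begin{equation}\label{eq:contain}
[F_i\cup D]\subset F_i\cup D^{(2)},
\end{equation}
where we identify $D$ with its set of sites. Let $x\in[F_i\cup D]\setminus F_i$ and $v\in V_i$. The half-space $J=\{y\in\Z^d:\<y-z,v\><s+1\}$ contains $D$, so either $x\in J$, or $x$ lies in a set $S$ spanned by $A'$ over $H_1\cup\dots\cup H_i\cup J$. In the latter case $S+Q_R$ meets $J$, since otherwise $S\subset F_i$. By (ii), in both cases $\<x-z,v\>\leq s+1+R+t\leq s+2t$. Also $\<x-z,-u_i\>\leq s$, since for $i\geq1$ the droplet meets $H_i$ and $x\notin H_i$. This proves~\eqref{eq:contain}.

In the same way, (i) shows that $F_k\setminus F_i$ lies within distance $2t$ of $\bigcup_{j>i}H_j$, and hence outside $D^{(3)}$. Let $G$ be the union of $F_k$ and the sets $[F_i\cup D]$ for all final droplets $D$, where $i$ is the type of $D$. By~\eqref{eq:contain}, $G$ agrees with $[F_i\cup D]$ on $D^{(3)}$. If $x+X\subset G$ for a rule $X$, then either $x+X\subset F_k$, or $x+X$ meets some $D^{(2)}$ and so lies in $D^{(3)}$. In both cases $x\in G$. Thus $G$ is closed, and
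\[
[H\cup A'\cup B]\subset F_k\cup\bigcup_D D^{(2)}.
\]
The components of $F_k\setminus H$ have diameter at most $t$, and the sets $D^{(2)}$ are more than $3t$ apart. So a connected subset of $[H\cup A'\cup B]\setminus H$ either has diameter at most $t$ or lies within distance $2t$ of a single $D^{(2)}$.
\end{proof}

Taking $A'=\emptyset$ and $t=2R$, and using the walls in~\eqref{eq:walls}, we obtain an extremal bound.

\begin{corollary}\label{co:extremal}
Fix a chain with $r(\U_{u_i})\geq2$ for $0\leq i\leq k$. Every set $S$ spanned by a set $Z$ over a base $H$ of the chain has diameter $O(|Z\cap S|)$. In particular, $[H\cup Z]\setminus H$ is finite whenever $Z$ is. \qed
\end{corollary}

\subsection{From one scale to the next}

A \emph{tree} is a finite set $\T$ of chains of length at most $r-1$, containing the empty chain, such that each of its chains of length at most $r-2$ has a system of walls in $\T$. Trees exist, by repeated use of~\eqref{eq:walls}.

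Fix a tree. A site is \emph{$(j,t)$-bad} if it lies in a set $S$ with $t<\diam(S)\leq3t$ that is spanned by $A$ over some base of some chain in $\T$ of length at most $j$. This event depends only on the sites within distance $3t$. Let $\pi_j(t)$ be its probability, which is the same for all sites.

\begin{lemma}\label{le:rec}
There is a constant $c>0$ such that, if $1\leq j\leq r-2$, $t\geq2R$, $n\geq t/c$ and $|Q_{3n}|\pi_j(t)\leq1$, then
\[
\pi_{j-1}(n)\leq\big(|Q_{3n}|\,\pi_j(t)\big)^{cn/t}.
\]
\end{lemma}

\begin{proof}
Obtain $A'$ from $A$ by deleting all $(j,t)$-bad sites. Then $A'$ spans no set of diameter greater than $t$ over a base of a chain in $\T$ of length at most $j$. Indeed, by Lemma~\ref{le:AL} it would span one of diameter in $(t,3t]$, and this would contain a bad site of $A'$.

Take a maximal set of $(j,t)$-bad sites in $Q_{3n}$ at mutual distances greater than $6t$, and let $m$ be its size. The cubes of radius $6t$ around these sites cover $(A\setminus A')\cap Q_{3n}$. If $\0$ is $(j-1,n)$-bad, then Lemma~\ref{le:cover}, applied with $6t$, gives $m\geq cn/t$. The lemma follows by a union bound, since sites more than $6t$ apart are bad independently.
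\end{proof}

Put $s:=p^{-1/(2d)}$. By Corollary~\ref{co:extremal}, if the tree is built from vectors satisfying~\eqref{eq:walls}, then
\begin{equation}\label{eq:crude}
\pi_{r-2}(s)\leq\big(|Q_{3s}|\,p\big)^{\Omega(s)}\leq e^{-\Omega(s)}.
\end{equation}
In fact~\eqref{eq:crude} holds for every tree, by the case $A'=\emptyset$ of Lemma~\ref{le:cover}.

\begin{proposition}\label{pr:lower}
Suppose that $s\leq t\leq p^{-O(1)}$ and that $\pi_{r-2}(t)\leq e^{-\Omega(t)}$ for some tree. Then $\tb\geq\exp_{(r-1)}(\Omega(t))$ with high probability.
\end{proposition}

\begin{proof}
Let $t_{r-2}:=t$ and $t_{j-1}:=\exp(\delta t_j)$ for $j=r-2,\dots,0$, where $\delta>0$ is a small constant. If $\pi_j(t_j)\leq\exp(-a_jt_j)$ and $\delta\leq a_j/(3d)$, then $|Q_{3t_{j-1}}|\pi_j(t_j)\leq\exp(-a_jt_j/2)$, and Lemma~\ref{le:rec} allows us to take $a_{j-1}=ca_j/2$. So, with high probability, $Q_{t_{j-1}}$ contains no $(j,t_j)$-bad site for any $0\leq j\leq r-2$. By~\eqref{eq:crude} we may also assume that $Q_t$ contains no $(r-2,s)$-bad site, and that $A\cap Q_s=\emptyset$.

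If $\tb\leq t_{-1}/R$, then $\0$ lies in a set $S\subset Q_{t_{-1}}$ spanned by $A$ over $\emptyset$. Lemma~\ref{le:AL} shows successively that $\diam(S)$ is at most $t_0,t_1,\dots,t_{r-2}$ and $s$. This is impossible, since $S$ meets $A$.
\end{proof}

The lower bound in Theorem~\ref{th:main}(iii) follows from the case $t=s$ and Lemma~\ref{le:speed}.

\section{Upper bounds: growth in a tube}\label{se:tube}

\subsection{Assisted families}

For the sake of Theorem~\ref{th:exponent}, we allow rules to consult the initial set.

\begin{definition}
An \emph{assisted family} $\V$ is a finite set of pairs $(X,Z)$ of finite subsets of $\Z^d$ with $\0\notin X$, which includes the pair $(\emptyset,\{\0\})$. In the $\V$-process, a site $x$ becomes infected if $x+X$ is infected and $x+Z\subset A$ for some $(X,Z)\in\V$. The \emph{support} of $\V$ is the union of the sets $X$, and
\[
\V_u:=\big\{(X\cap u^\perp,Z) \,:\, (X,Z)\in\V\text{ and }\<x,u\>\leq0\text{ for all }x\in X\big\}.
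\]
\end{definition}

The $\V$-process starts with nothing infected; the pair $(\emptyset,\{\0\})$ then infects the sites of $A$. We identify $\U$ with the assisted family consisting of this pair and the pairs $(X,\emptyset)$ for $X\in\U$. As before, there are finitely many families $\V_u$, and~\eqref{eq:iterate} holds.

Let $\theta(\V,\Lambda)$ be the probability that the $\V$-process in $\Lambda$ never infects $\0$. We say that $\V$ \emph{has scale} $L=L(p)$ if there is a constant $C$ such that
\[
\theta\big(\V,Q_{Lm^C}\big)\leq e^{-m}\qquad\text{for all }m\geq2.
\]

For a finite set $Y$ of sites, write
\[
W_u:=\spn(Y\cap u^\perp),\qquad Y_u:=Y\cap\H_u\qquad\text{and}\qquad E_u(\ell):=(Q_\ell\cap W_u)+Y_u.
\]
If $Y$ is the support of $\V$, then the $\V_u$-process evolves separately on each coset of $W_u$, and we have the following observation.
\begin{equation}\label{eq:lift}
\parbox{0.86\textwidth}{If the $\V_u$-process in $x+\Lambda$ infects $x$, then so does the $\V$-process in $x+\Lambda$, once the set $x+(\Lambda\cap W_u)+Y_u$ is infected.}
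\end{equation}

\subsection{Moving a zonotope}

\begin{lemma}\label{le:sweep}
Let $k\geq1$ and let $Y\subset\Z^k$ be finite. There is a positive integer $\kappa$ such that for every $\ell\geq1$ there is a polytope $P$, with $\0\in P\subset[-\kappa\ell,\kappa\ell]^k$, having the following property. For every $e\in\Z^k$, the sites of $(P+[\0,e])\setminus P$ can be ordered so that for each of them, $x$, there is a vector $u$ with $\<u,e\>>0$ for which every site of $x+E_u(\ell)$ lies in $P$ or precedes $x$.
\end{lemma}

\begin{proof}
Choose $\lambda$ such that, for every $Y'\subset Y$, the unit ball of $\spn(Y')$ lies in the convex hull of $\0$ and $\pm\lambda Y'$. Let $V$ consist of the standard basis vectors and the vectors $y+\sigma\lambda\ell y'$, where $y,y'\in Y$ and $\sigma\in\{0,\pm1\}$. Then
\begin{equation}\label{eq:hull}
E_u(\ell)\subset\conv\big\{v\in V \,:\, \<v,u\><0\big\}\qquad\text{for every }u.
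\end{equation}
Let $P:=\sum_{v\in V}[\0,v]-a$, where $a$ is a point of this Minkowski sum. Since $|V|=O(1)$, the diameter of $P$ is $O(\ell)$.

Given $e\neq\0$, call a facet of $P$ forward if its outer normal $u$ can be scaled so that $\<u,e\>=1$. Suppose that, for some real $t$, two forward facets of $P+te$, with normals $u\neq u'$, both contain lattice points. Subtracting the two equations eliminates $t$, and confines $\<a,u-u'\>$ to a countable set. We may therefore choose $a$ so that this never happens, for any $e\in\Z^k$.

Order the sites by their entrance times $t(x):=\min\{t\geq0:x\in P+te\}$, breaking ties arbitrarily. If $t=t(x)>0$, then $x$ lies on a forward facet of $P+te$; let $u$ be its normal. Write $x=te-a+\sum_v\beta_vv$ with $0\leq\beta_v\leq1$. Since $x$ maximizes $\<\cdot,u\>$, we have $\beta_v=0$ whenever $\<v,u\><0$, and so $x+v\in P+te$ for all such $v$. By~\eqref{eq:hull}, every $y\in x+E_u(\ell)$ lies in $P+te$. It does not lie on the facet with normal $u$, nor, by the choice of $a$, on any other forward facet. Hence $t(y)<t(x)$.
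\end{proof}

\begin{lemma}\label{le:supertube}
Let $e\in\Z^d\setminus\{\0\}$, and suppose that every forward family $\V_u$ contains $(\emptyset,\emptyset)$. Then there is a constant $C$ such that $\theta(\V,\TT(C,p^{-C}m))\leq e^{-m}$ for all $m\geq1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:sweep} to the support of $\V$, with $\ell=1$. For each forward $u$ there is a pair $(X,\emptyset)\in\V$ with $X\subset E_u(1)$. So if $t$ is a positive integer and all sites of $P-te$ lie in $A$, then the process in $\TT(\kappa,t)$ infects $\0$. Now try $\lceil mp^{-|Q_\kappa|}\rceil$ values of $t$, spaced $3\kappa$ apart.
\end{proof}

\subsection{Growing a tube}

The next proposition is the main step of the paper.

\begin{proposition}\label{pr:tube}
Let $\V$ be an assisted family with support $Y$, let $e\in\Z^d\setminus\{\0\}$, and let $k$ be the dimension of $W:=\spn(Y\cup\{e\})$. Suppose that every forward family $\V_u$ has scale $L\geq1/p$. Then there are a constant $C$ and a function $N=N(p)\geq L$ such that
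\begin{equation}\label{eq:tube}
\theta\big(\V,\TT(Lm^C,Nm^C)\big)\leq e^{-m}\qquad\text{for all }m\geq\log N.
\end{equation}
Moreover, $\log N$ is $O(\log L)$ if $k=1$, at most $L(\log L)^{O(1)}$ if $k=2$, and at most $L^{O(1)}$ in general. In particular, $\V$ has scale $N^2$.
\end{proposition}

\begin{proof}
The last assertion follows on applying~\eqref{eq:tube} with $m\log N$ in place of $m$. We prove the rest by induction on $k$. If $k=1$, then each forward family has empty support. It must contain $(\emptyset,\emptyset)$, since otherwise $\theta(\V_u,Q_n)$ would not tend to zero as $n\to\infty$. So Lemma~\ref{le:supertube} applies.

Let $k\geq2$. We only need to run the process on the lattice $W\cap\Z^d$. We may assume that $e$ is primitive, and identify this lattice with $\Z\times\Z^{k-1}$ so that $e$ is the first basis vector. This changes distances by a bounded factor, which is absorbed by $C$. For the rest of the proof, cubes and tubes are taken in these coordinates, and $\bar Q_n$ denotes the cube in $\Z^{k-1}$.

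Call $u\in\R^k\setminus\{\0\}$ \emph{lateral} if $\<u,e\>=0$. For lateral $u$, the support of $\V_u$ and the vector $e$ lie in $u^\perp$, and by~\eqref{eq:iterate} the forward families of $\V_u$ are forward families of $\V$. So, by induction, all lateral families satisfy~\eqref{eq:tube} with some $N'\geq L$ in place of $N$. For $m\geq\log N'$ put
\[
\ell:=\lceil Lm^{C_0}\rceil\qquad\text{and}\qquad h:=\lceil N'm^{C_0}\rceil,
\]
where $C_0$ is a large constant. Call a site $x$ \emph{$m$-good} if it is infected by the $\V_u$-process in $x+Q_\ell$ for every forward $u$, and by the $\V_u$-process in $x+\TT(\ell,h)$ for every lateral $u$. This is an increasing event of probability $1-O(e^{-m})$.

Let $\kappa$ be valid in Lemma~\ref{le:sweep} both for $Y$ and for its projection $\bar Y$ to $\Z^{k-1}$. We have two deterministic ways of growing.

\smallskip
\emph{Advancing.} Suppose that $z+Q_{\kappa\ell}$ is infected, and that all sites within distance $\kappa\ell$ of the segment $[z,z+te]$ are $m$-good, where $t\geq0$ is an integer. Then the process in the $2\kappa\ell$-neighbourhood of the segment infects $z+te$. This is immediate from Lemma~\ref{le:sweep} and~\eqref{eq:lift}.

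\smallskip
\emph{Widening.} Let $n\geq2\kappa\ell$ and $g:=3h|\bar Q_{2n}|$. Suppose that $[a,b]\times\bar Q_{\kappa\ell}$ is infected, and that all sites of $\Gamma:=[a,b]\times\bar Q_{2n}$ are $m$-good. Then the process in $\Gamma$ infects $[a+g,b-g]\times\bar Q_n$.

To see this, let $\bar z\in\bar Q_n$ and apply Lemma~\ref{le:sweep} to $\bar Y$ and the vector $\bar z$. We obtain a polytope $\bar P$ and an ordering $\bar x_1,\bar x_2,\dots$ of at most $|\bar Q_{2n}|$ sites, and $\bar z$ lies in $\bar P$ or among these sites. We claim that $[a+3ih,b-3ih]\times\{\bar x_i\}$ becomes infected for each $i$. The vector $u$ supplied for $\bar x_i$ may be regarded as a lateral vector. The set $(\TT(\ell,h)\cap W_u)+Y_u$ has first coordinates in $[-3h,3h]$, and it projects into the set $E_u(\ell)$ defined from $\bar Y$. So the claim follows from~\eqref{eq:lift} by induction on $i$.

\smallskip
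We now alternate the two. Let $m_j:=2^jC_1\log N'$ for $j\geq0$, where $C_1$ is a large constant, and let $\ell_j$ and $h_j$ be the corresponding lengths. Put
\[
n_j:=2\kappa\ell_j,\qquad s_j:=4h_j|\bar Q_{2n_{j+1}}|\qquad\text{and}\qquad\Gamma_j:=[-3s_j,3s_j]\times\bar Q_{2n_{j+1}}.
\]
Suppose that $Q_{n_j}$ is infected and that all sites of $\Gamma_j$ are $m_j$-good. Advancing from each site of $\{0\}\times\bar Q_{\kappa\ell_j}$, the process in $\Gamma_j$ infects $[0,2s_j]\times\bar Q_{\kappa\ell_j}$. By widening, it then infects $s_je+Q_{n_{j+1}}$, and we can continue from this cube. We have $|\Gamma_j|\leq(N'm_j)^{O(1)}$, with an exponent independent of $C_1$. So, if $C_1$ is large, the probability that all the sites required at all stages are good is at least
\[
1-\sum_{j\geq0}|\Gamma_j|\cdot O(e^{-m_j})\geq1/2.
\]

To start the growth, it is enough that $A$ should contain the sites of $Q_{n_0}$ within a suitable constant distance of its boundary. Indeed, no site outside $Q_{n_0}$ depends on whether the deeper sites are infected, and $s_0e+Q_{n_1}$ is disjoint from $Q_{n_0}$. By Harris's inequality, there is therefore a number $\rho\in(0,1)$ with
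\begin{equation}\label{eq:rho}
\log(1/\rho)=O\big(n_0^{k-1}\log(1/p)\big)\leq L^{k-1}(\log N')^{O(1)}
\end{equation}
such that the following holds for every $j\geq1$. With probability at least $\rho$, the process in
\[
\Delta_j:=[-\sigma_j,\sigma_j]\times\bar Q_{2n_j},\qquad\text{where }\sigma_j:=4(s_0+\dots+s_{j-1}),
\]
infects all of $Q_{n_j}$.

Set $N:=(N'/\rho)^{C_2}$, where $C_2\geq C_1$ is a large constant. The stated bounds on $\log N$ follow from~\eqref{eq:rho} and the induction hypothesis. Given $m\geq\log N$, choose $j\geq1$ with $3m\leq m_j\leq6m$, and consider the boxes $\Delta_j-3i\sigma_je$ for $1\leq i\leq\lceil2m/\rho\rceil$. The processes in them are independent, so with probability at least $1-e^{-2m}$ one of them infects its central cube.

All these boxes lie in a tube $\TT=\TT(2n_j,O(m\sigma_j/\rho))$. This has width at most $Lm^{O(1)}$, and $|\TT|\leq Nm^{O(1)}$ if $C_2$ is large. If every site of $\TT$ is $m_j$-good, then the infected cube advances to the origin inside $\TT$. Hence
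\[
\theta(\V,\TT)\leq e^{-2m}+Nm^{O(1)}e^{-3m}\leq e^{-m}.\qedhere
\]
\end{proof}

\begin{corollary}\label{co:scale}
A family of resistance $0$ has scale $1$, and a family of resistance $1\leq r<\infty$ has scale $\exp_{(r-1)}(p^{-O(1)})$.
\end{corollary}

\begin{proof}
The first claim is trivial. For the second, take $e\in\Z^d$ from Lemma~\ref{le:r}(i). Use Lemma~\ref{le:supertube} if $r=1$, and Proposition~\ref{pr:tube} and induction if $r\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tube}]
Take $e\in\Z^d$ from Lemma~\ref{le:r}(i). By Corollary~\ref{co:scale}, Proposition~\ref{pr:tube} applies with $L=\exp_{(r-2)}(p^{-O(1)})$, and we may assume that $C\geq1$. Put $m:=2K\log N$, $w:=Lm^C$ and $h:=Nm^C$. Then $w\leq L^{O(1)}$ and $h\leq N^2\leq\exp(w)$, and $e^{-m}\leq h^{-K}$.
\end{proof}

\section{The upper bound for critical families}\label{se:upper}

\subsection{Energy barriers in a tube}

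\begin{definition}
A site $x$ is \emph{$k$-reachable from $B$ in $\Lambda$} if there is a legal path from $B$ to $B\cup\{x\}$, each term of which consists of $B$ and at most $k$ further sites of $\Lambda$.
\end{definition}

This property is preserved when $B$ or $\Lambda$ is enlarged. So if every site of a set $F$ is $k$-reachable from $B$, then we can pass from $B$ to $B\cup F$ with at most $k+|F|$ extra infections at any time.

\begin{lemma}\label{le:bisect}
Let $2\leq w\leq h$ and $\Lambda\subset\TT(w,h)$. If the bootstrap process in $\Lambda$ started from a set $B$ infects $x$, then $x$ is $O(w^{d-1}\log h)$-reachable from $B$ in $\Lambda$.
\end{lemma}

\begin{proof}
Slice the tube according to a coordinate in which $e$ is non-zero. There are $O(h)$ slices, each of size $O(w^{d-1})$. We show by induction on $j$, for all $B$, that if $\Lambda$ lies in $2^j$ consecutive slices then $x$ is $C(j+1)w^{d-1}$-reachable.

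We may assume that $x\notin B$. Let $\Sigma$ consist of $x$ and the sites of $\Lambda$ in the middle $R$ slices. The rest of $\Lambda$ splits into two parts, more than $R$ apart, each lying in $2^{j-1}$ consecutive slices; both are empty if $2^j\leq R$. Run the process one site at a time until $x$ is infected. Let $y_1,\dots,y_m=x$ be the sites of $\Sigma\setminus B$ that it infects, in order, and put $B_i:=B\cup\{y_1,\dots,y_i\}$.

Suppose that $y_i$ was infected by the rule $X$. Each site of $(y_i+X)\setminus B_{i-1}$ lies in one of the two parts, and is infected by the process in that part started from $B_{i-1}$. By induction, we can pass from $B_{i-1}$ to $B_{i-1}\cup(y_i+X)$ with at most $Cjw^{d-1}+|X|$ extra infections. We then infect $y_i$ and retrace our steps, keeping $y_i$ infected, to arrive at $B_i$. Having reached $B_m$, we retrace the whole path from $B$ to $B_{m-1}$, keeping $x$ infected. We never use more than $Cjw^{d-1}+|Q_R|+|\Sigma|$ sites outside $B$.
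\end{proof}

\subsection{From energy barriers to relaxation}

The following lemma is a special case of the constrained Poincar\'e inequality of Martinelli and Toninelli~\cite{MT}. We include the short proof. Call $u$ \emph{generic} if it is orthogonal to no non-zero lattice vector.

\begin{lemma}\label{le:MT}
Let $u$ be generic, let $\Lambda\subset\H_u$ be finite, and let $G$ be an event depending only on the sites of $\Lambda$. Let $\chi_x$ be the indicator of its translate by $x$. If $\epsilon:=1-\mu(G)$ satisfies $\epsilon(|\Lambda|+1)\leq1/4$, then every local function $\varphi$ satisfies
\[
\Var(\varphi)\leq4\sum_x\mu\big(\chi_x\Var_x(\varphi)\big).
\]
\end{lemma}

\begin{proof}
Order the sites by $\<\cdot,u\>$, and write $\mu_S$ for the average over the states in $S$. Let $\hat\varphi(I)$, for finite $I\subset\Z^d$, be the coefficients of $\varphi$ in the orthonormal Fourier--Walsh basis of $L^2(\mu)$. Put $\psi_x:=\varphi-\mu_x\varphi$. Then $\mu_{x+\H_u}\psi_x$ is the sum of the terms with $\min I=x$, so $\Var(\varphi)=\sum_x\|\mu_{x+\H_u}\psi_x\|_2^2$.

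Split $\psi_x$ as $\chi_x\psi_x+(1-\chi_x)\psi_x$. By Jensen's inequality, $\|\mu_{x+\H_u}(\chi_x\psi_x)\|_2^2\leq\mu(\chi_x\Var_x(\varphi))$. For the other term, average first over $S:=x+(\H_u\setminus\Lambda)$, and then apply the Cauchy--Schwarz inequality on $x+\Lambda$, to get
\[
\big\|\mu_{x+\H_u}\big((1-\chi_x)\psi_x\big)\big\|_2^2\leq\epsilon\|\mu_S\psi_x\|_2^2=\epsilon\sum_{I\ni x,\ I\cap S=\emptyset}\hat\varphi(I)^2.
\]
Each set $I$ in this sum has $\min I\in x+(\Lambda\cup\{\0\})$, so it occurs for at most $|\Lambda|+1$ sites $x$. Thus $\Var(\varphi)\leq2\sum_x\mu(\chi_x\Var_x(\varphi))+2\epsilon(|\Lambda|+1)\Var(\varphi)$.
\end{proof}

\begin{proposition}\label{pr:gap}
Let $e\in\Z^d\setminus\{\0\}$ be such that every forward family $\U_u$ has finite resistance. Let $1\leq w\leq h$ and $h\geq1/p$, and write $\TT=\TT(w,h)$. If $\0$ is $k$-reachable from $A\cap\TT$ in $\TT$ with probability at least $1-h^{-3d}$, then
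\[
\log\Trel\leq O\big((k+w^d)\log h\big).
\]
\end{proposition}

\begin{proof}
Fix a generic forward $u$. By Lemma~\ref{le:r}(i) we have $r(\U_u)=0$, so some rule $X$ lies in $\H_u$. We first use this rule to move our tubes behind the origin. Choose $b=O(w)$ larger than $\<z,u\>$ for all $z\in\TT\cup Q_R$. Let $F$ be the set of non-empty sums $y$ of elements of $X$, with repetitions allowed, such that $\<y,u\>\geq-2b$. Let $F':=\{y\in F:\<y,u\>\leq-b\}$. Then $F\subset Q_{O(w)}$, and $y+X\subset F$ whenever $y=\0$ or $y\in F\setminus F'$. So, once $F'$ is infected, the rest of $F$ can be infected in increasing order of $\<\cdot,u\>$, and then the origin can be flipped.

The set $\Lambda:=F\cup(F'+\TT)$ lies in $\H_u$ and has size $O(h^d)$. Let $G$ be the event that every $y\in F'$ is $k$-reachable from $A\cap(y+\TT)$ in $y+\TT$. It fails with probability $O(h^{-2d})$, so Lemma~\ref{le:MT} applies.

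Let $\omega\in G$. Infect $F'$ and then $F$, flip the origin, and undo the earlier steps; they are still legal, since they depend only on sites of $\Lambda$. This gives a legal path from $\omega$ to $\omega\triangle\{\0\}$. Its terms have the form $\omega\triangle I$, where $I\subset\Lambda':=\Lambda\cup\{\0\}$ and $|I|\leq k':=k+|F|+1$. There are at most $J:=(|\Lambda|+2)^{k'}$ such sets $I$, so after erasing loops the path has at most $J$ steps. Since $\Var_y(\varphi)(\omega)=p(1-p)(\varphi(\omega\triangle\{y\})-\varphi(\omega))^2$, the Cauchy--Schwarz inequality gives
\[
\big(\chi_{\0}\Var_{\0}(\varphi)\big)(\omega)\leq J\sum_I\sum_{y\in\Lambda'}\big(c_y\Var_y(\varphi)\big)(\omega\triangle I).
\]
The map $\omega\mapsto\omega\triangle I$ changes probabilities by a factor of at most $p^{-k'}$. Integrating, summing over all translates and using Lemma~\ref{le:MT}, we obtain $\Trel\leq4|\Lambda'|J^2p^{-k'}\leq h^{O(k')}$.
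\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}\textup{(iii)}]
The lower bound was proved in Section~\ref{se:lower}. Take $e$, $w$ and $h$ from the proof of Theorem~\ref{th:tube}, with $K=3d$. Lemma~\ref{le:bisect} and Proposition~\ref{pr:gap} give
\begin{equation}\label{eq:final}
\log\Trel\leq O\big(w^d(\log h)^2\big)=O\big(w^{d+2}\big),
\end{equation}
which is at most $\exp_{(r-2)}(p^{-O(1)})$.
\end{proof}

\section{Supercritical and subcritical families}\label{se:super}

For rooted families we need a weak form of a theorem of Mar\^ech\'e~\cite{Ma}. We give a version of her argument.

\begin{lemma}\label{le:rooted}
Let $u_1,\dots,u_d$ be linearly independent stable vectors, scaled so that the norm $|x|:=\max_i|\<x,u_i\>|$ is at most $1$ on $Q_R$. Let $B(s):=\{x\in\Z^d:|x|\leq s\}$. If a legal path starts with no infected site in $B(4^k)$, and never has more than $k$ there, then it never infects the origin.
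\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Let $k\geq1$ and $s:=4^{k-1}$, and suppose that the origin is infected. By induction, at some time $B(s)$ contains $k$ infected sites, and so the rest of $B(4s)$ is healthy. Follow the path backwards from this time.

While the shell $\Sigma:=B(3s)\setminus B(2s)$ is healthy, flips in $B(2s)$ use only infected sites of $B(2s)$. Since $u_i$ is stable, they do not change the maximum of $\<\cdot,u_i\>$ over those sites, which lies in $[-s,s]$. So for each $y\in\Sigma$ there is an infected site in $B(2s)\setminus(y+B(s))$, and $y+B(s)$ contains at most $k-1$ infected sites. This remains true up to and including the first step that infects a site of $\Sigma$. As $y+B(s)$ was healthy to begin with, the induction hypothesis shows that there is no such step. Hence $B(2s)$ never becomes healthy, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}\textup{(i)}, \textup{(ii)} and \textup{(iv)}]
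Let $\U$ be supercritical. By Lemmas~\ref{le:r}(i) and~\ref{le:supertube}, the origin is infected in a tube with $w=O(1)$ and $h=p^{-O(1)}$, with probability at least $1-e^{-1/p}$. Lemma~\ref{le:bisect} and Proposition~\ref{pr:gap} give the upper bound in (ii).

If $\U$ is rooted, choose $k=\Theta(\log(1/p))$ so that $B(4^k)$ has at most $p^{-1/2}$ sites. With high probability this set is initially healthy. By stationarity, the expected number of clock rings in it, up to time $t$, that occur while it contains at least $k$ infected sites is at most $tp^{-1/2}p^{k/2}$. So $\tau\geq p^{-k/4}$ with high probability, by Lemma~\ref{le:rooted} applied with all sites outside $B(4^k)$ regarded as infected.

Now let $\U$ be unrooted. The stable vectors span a proper rational subspace, so we may take $e\in\Z^d$ orthogonal to it. Let $P$ be as in the proof of Lemma~\ref{le:supertube}, and let $K_t$ be the set of sites of $P-te$. By Lemma~\ref{le:sweep}, applied to $e$ and to $-e$, there are increasing legal paths from both $K_t$ and $K_{t-1}$ to the set of sites of $P-te+[\0,e]$. So there is a legal path from $K_t$ to $K_0\ni\0$ whose terms have bounded size. If $K_t\subset A$, then following this path, and retracing it with the origin kept infected, shows that $\0$ is $O(1)$-reachable. Proposition~\ref{pr:gap} gives $\Trel\leq p^{-O(1)}$. For the lower bounds, the indicator that $\0$ is infected shows that $\Trel\geq1/\mu(c_{\0})=\Omega(1/p)$. Also, with high probability $A$ has no site within distance $p^{-1/(2d)}$ of the origin, so $\tau=\Omega(p^{-1/(2d)})$ by Lemma~\ref{le:speed}.

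Finally, if $\U$ is subcritical, then $\P(\0\notin[A])>0$ for all sufficiently small $p$; this is the main theorem of~\cite{BBMSsub} (see also~\cite{HS}). Part (iv) follows from Lemma~\ref{le:speed} and~\eqref{eq:taurel}.
\end{proof}

\section{Families of resistance $d$}\label{se:top}

In this section we prove Theorem~\ref{th:exponent}. Throughout, $r(\U)=d\geq3$ and $\alpha=\alpha(\U)$. As in the plane~\cite{BDMS}, growth is governed by clusters of $\alpha$ nearby sites.

\subsection{Growth next to a flag}

\begin{lemma}\label{le:flag}
Let $f$ be tight, let $Z$ be finite, and let $G:=[\H_f\cup Z]\setminus\H_f$. If $f$ is not full, then $G$ is finite. If $f$ is full, then $G$ lies in finitely many lines parallel to $W_f$.
\end{lemma}

\begin{proof}
For the empty flag this is Corollary~\ref{co:extremal}. Let $f=(g,v)$. We have $\H_f\subset\bar\H_g$, and $\bar\H_g$ is either $\Z^d$ or a translate of $\H_g$, so $G\setminus W_g$ is finite by induction. Hence all but finitely many sites of $G\cap W_g$ are infected by rules contained in $\bar\H_g$. It follows that $G\cap W_g$, which is disjoint from $\H_v$, lies in the $\U_g$-closure of $\H_v\cup Z'$ for some finite $Z'$.

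If $f$ is not full, apply Corollary~\ref{co:extremal} to the family $\U_g$ and the chain consisting of the normalized vector $v$. If $f$ is full, then $v$ is stable for $\U_g$, so $G\cap W_g$ lies in a strip of bounded width in the plane $W_g$.
\end{proof}

\begin{lemma}\label{le:uniform}
Let $f$ be tight and let $a$ be an integer, with $a<\alpha(f)$ if $f$ is full. Then the sets spanned over translates of $\H_f$ by at most $a$ sites have bounded diameter.
\end{lemma}

\begin{proof}
Suppose that $S_n$ is spanned over a translate $H_n$ by a set $Z_n$ of size at most $a$, and that $\diam(S_n)\to\infty$. Passing to a subsequence, we may write $Z_n=\bigcup_j(Z^j+z_n^j)$, where the sets $Z^j$ are fixed, the distances between the sites $z_n^j$ tend to infinity, and each $H_n-z_n^j$ converges pointwise to a set $H^j$.

A pointwise limit of translates $y_n+\H_f$ is $\Z^d$ or a translate of $\H_g$ for an initial segment $g$ of $f$. To see this, pass to a subsequence on which each $\<y_n,v_i\>$ is constant or tends to $\pm\infty$, and let $g$ be the longest initial segment on which they are constant; the limit is a translate of $\H_g$ or of $\bar\H_g$. So $G^j:=[H^j\cup Z^j]\setminus H^j$ is finite, by Lemma~\ref{le:flag} or the definition of $\alpha(f)$. For large $n$, the set $H_n\cup\bigcup_j(G^j+z_n^j)$ is closed, and so $S_n$ lies in one of the sets $G^j+z_n^j$. This is a contradiction.
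\end{proof}

Fix $0<\epsilon<1/2$, and put $K:=\lceil(\alpha d+2)/\epsilon\rceil$. Call a flag $f$ \emph{hard} if it is tight and $\alpha(f)\geq\alpha$. Let $D\geq2R$ be a bound in Lemma~\ref{le:uniform} for all tight flags that are not full, with $a=K$, and for all hard full flags, with $a=\alpha-1$. A \emph{cluster} is a set of $\alpha$ sites of diameter at most $3D$.

\begin{lemma}\label{le:step}
There is a constant $M_0\geq D$ with the following property. Let $f$ be hard and full, and let $Z$ contain neither $K$ disjoint clusters nor a set of $K$ sites of diameter at most $3D$. Then every set $S$ spanned by $Z$ over a translate of $\H_f$ has $\diam_{W_f}(S)\leq M_0$.
\end{lemma}

\begin{proof}
We may assume that the translate is $\H_f$ itself. Write $f=(g,v)$, and fix a site $y\in W_g$ with $\<y,v\>>0$. All clusters in $Z$ lie within distance $6D$ of some set of fewer than $K$ sites. So for some $0\leq j=O(KD)$, the line $\ell:=jy+W_f$ is at distance more than $7D$ from every cluster in $Z$. Let $H':=jy+\H_f\supset\H_f$.

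We claim that every set spanned by $Z$ over $H'$ has diameter at most $D$. Otherwise there is one, $S'$, with diameter in $(D,3D]$, and it contains fewer than $K$ sites of $Z$. Consider a real cube of radius $4D$ centred at a site of $S'$. If the cube meets $\ell$, then $S'$ contains fewer than $\alpha$ sites of $Z$. If it does not, then $H'$ agrees on the cube with $\H_g$ or with $\bar\H_g$. Both cases contradict the choice of $D$.

Since $S\subset[H'\cup Z]$, either $\diam(S)\leq D$, or $S$ lies within distance $D+R$ of the strip $H'\setminus\H_f$. This strip has $\diam_{W_f}=O(KD)$.
\end{proof}

\subsection{The lower bound}

Choose $M$ so large that, for every tight full flag $f$, each site within distance $3M_0+2R$ of $W_f$ lies in $Q_M+(W_f\cap\Z^d)$. Say that a vector $u$ \emph{represents} a flag $f$ if $u\perp W_f$ and $\H_u\cap Q_M=\H_f\cap Q_M$. In this case $\U_u=\U_f$.

We build a tree in which each $u_i$ either has $r(\U_{u_i})=\infty$ or represents a hard flag of length at most $i$. To begin with, $u_0=\0$ represents the empty flag. Let $i\leq d-2$. If $r(\U_{u_i})=\infty$, choose $V_i$ by~\eqref{eq:walls}. If $u_i$ represents a hard flag $f$, then by Definition~\ref{de:alpha} and compactness, $W_f$ is positively spanned by finitely many unit vectors $v$ with $\alpha(f,v)\geq\alpha$. Add to these a basis of $W_f^\perp\cap u_i^\perp$ and its negative, to get a set that positively spans $u_i^\perp$. Let $V_i$ consist of the normalized vectors $u_i+\eta v$, with $\eta>0$ small. For $v$ of the first kind, this vector represents the hard flag $(f,v)$ or induces a family of infinite resistance. For $v$ of the second kind, it represents $f$.

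Call a chain of this tree \emph{special} if its last vector represents a full flag $f$. Its vectors then represent the successive initial segments of $f$. All other chains satisfy the hypothesis of Corollary~\ref{co:extremal}, so there is a constant $t\geq M_0$ that bounds the diameter of any set spanned over one of their bases by at most $K$ sites.

\begin{lemma}\label{le:sharpbase}
For this tree and $n:=p^{-\alpha+\epsilon}$, we have $\pi_{d-2}(n)\leq p^{\Omega(n)}$.
\end{lemma}

\begin{proof}
An \emph{obstruction} is either a set of $K$ sites of diameter at most $3t$, or a union of $K$ disjoint clusters that has $\diam_{W_f}\leq3t$ for some tight full flag $f$. The expected number of obstructions in $A\cap Q_{3n}$ is
\[
O\big(n^dp^K\big)+O\big(n^{d-1}(np^\alpha)^K\big)\leq p,
\]
so the probability that there are $m$ disjoint ones is at most $p^m$. Take a maximal collection of disjoint obstructions in $A\cap Q_{3n}$, say $m$ of them, and delete their sites to leave a set $A'$ with no obstruction. We show that $A'$ satisfies the hypotheses of Lemma~\ref{le:cover} for every chain of the tree of length at most $d-2$. This suffices: we deleted at most $\alpha Km$ sites, so if $\0$ is $(d-2,n)$-bad then $m=\Omega(n)$.

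Over a base of a chain that is not special, $A'$ spans no set of diameter in $(t,3t]$, since such a set would contain fewer than $K$ sites of $A'$. By Lemma~\ref{le:AL}, it spans no set of diameter greater than $t$.

Now let $H$ be a base of a special chain, with flag $f$. Since $u_{d-1}\perp W_f$, it is enough to show that every set $S$ spanned by $A'$ over $H$ has $\diam_{W_f}(S)\leq M_0$. If not, we may assume that $M_0<\diam_{W_f}(S)\leq3M_0$. Let $\Gamma:=S+Q_R$, and let $y$ be a lowest site of $\Gamma\setminus H$ in the order given by $f$. Then $\Gamma\cap(y+\H_f)\subset H$. Conversely, if $x\in\Gamma\cap H$, then $\<x-y,u_i\><0$ for some $i$. Since $x-y\in Q_M+(W_f\cap\Z^d)$ and $u_i$ represents an initial segment of $f$, this implies that $x-y\in\H_f$. Thus $H$ agrees with $y+\H_f$ on $\Gamma$, and $S$ is spanned by $A'\cap S$ over $y+\H_f$. As $A'$ has no obstruction, this contradicts Lemma~\ref{le:step}.
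\end{proof}

Since $\epsilon$ was arbitrary, the lower bounds in Theorem~\ref{th:exponent} follow from Lemma~\ref{le:sharpbase}, Proposition~\ref{pr:lower} and Lemma~\ref{le:speed}.

\subsection{The upper bound}

An optimal set $Z$ in Definition~\ref{de:alpha} need not lie on the line $W_f$, and in that case $\U_f$ cannot make use of it. This is the reason for introducing assisted families. We define $\V_f$ by iteration, as we did $\U_f$.

\begin{lemma}\label{le:assist}
There is an assisted family $\V\supset\U$ such that $\0\in[X\cup Z]$ for all $(X,Z)\in\V$, and such that $\V_f$ has scale $p^{-\alpha(f)}$ for every tight full flag $f$.
\end{lemma}

\begin{proof}
Fix such a flag, and a set $Z$ of size $\alpha(f)$ for which $G:=[\H_f\cup Z]\setminus\H_f$ is infinite. By Lemma~\ref{le:flag}, there is a highest line $\ell$ parallel to $W_f$ containing infinitely many sites of $G$, and only finitely many sites of $G$ lie above it. So all but finitely many sites of $G\cap\ell$ are infected by rules contained in $\bar\H_f$. Hence some finite set $G_0\subset G\cap\ell$ has infinite $\U_f$-closure.

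For each $x\in G_0$ we have $\H_f-x\subset\H_f$, so there is a finite set $X\subset\H_f$ with $\0\in[X\cup(Z-x)]$. Add the pair $(X,Z-x)$ to $\V$. Then $(\emptyset,Z-x)\in\V_f$.

For large $n$, the $\U_f$-process in $Q_n$ started from $G_0$ comes within distance $R$ of the boundary, so it infects $\Omega(n)$ sites $y$. If $Z-y\subset A$ for one of these, then the $\V_f$-process in $Q_{2n}$ infects $G_0-y$, and then the origin. Among the sets $Z-y$ there are $\Omega(n)$ disjoint ones, so $\theta(\V_f,Q_{2n})\leq\exp(-\Omega(p^{\alpha(f)}n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exponent}]
It remains to prove the upper bounds. Take $\V$ from Lemma~\ref{le:assist}. We claim that if $f$ is tight, $\alpha(f)\leq\alpha$ and $\dim W_f=k$, then $\V_f$ has scale
\[
L_k=\exp_{(k-1)}\big(p^{-\alpha}(\log(1/p))^{O(1)}\big).
\]
For $k=1$ this is Lemma~\ref{le:assist}. Let $k\geq2$. The directions $v$ in $W_f$ with $\alpha(f,v)>\alpha$ form a finite union of rational cones. So, as in Lemma~\ref{le:r}(i), there is a non-zero lattice vector $e\in W_f$ such that $\alpha(f,v)\leq\alpha$ for all forward unit vectors $v\in W_f$. The forward families of $\V_f$ are the corresponding families $\V_{(f,v)}$. If $(f,v)$ is tight, this family has scale $L_{k-1}$ by induction. Otherwise it contains $\U_{(f,v)}$, which has resistance at most $k-2$, so it has scale $L_{k-1}$ by Corollary~\ref{co:scale}. Proposition~\ref{pr:tube} now gives the claim, using its sharper bound when $k=2$.

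For the empty flag, apply~\eqref{eq:tube} with $m=6d\log N$. Any site infected by the $\V$-process in a tube is infected by the bootstrap process in a tube that is wider by a constant. We thus obtain a tube $\TT(w,h)$, with $1/p\leq w\leq h\leq N^2$ and $w,\log h\leq L_{d-1}^{O(1)}$, in which the bootstrap process infects $\0$ with probability at least $1-h^{-3d}$. On this event $\tb\leq|\TT(w,h)|$. As in~\eqref{eq:final}, we also have $\log\Trel\leq L_{d-1}^{O(1)}$. Since $d\geq3$,
\[
L_{d-1}^{O(1)}\leq\exp_{(d-2)}\big(p^{-\alpha+o(1)}\big),
\]
and the theorem follows.
\end{proof}

The last line explains the difference from the plane. An energy barrier costs at most a power of the width of the tube. When $d=2$ such a power changes the exponent of $p$, and when $d\geq3$ it does not.

\section{Open problems and conjectures}\label{se:open}

{\bf Comparison with the bootstrap process.} For $r<d$, Theorem~\ref{th:main} shows that $\tau$ and $\tb$ are towers of the same height, but does not compare their exponents. We expect the phenomenon of Theorem~\ref{th:exponent} to hold whenever $r\geq3$, even where the exponent cannot be computed.

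\begin{conjecture}
Let $3\leq r(\U)\leq d$, and let $T_{\mathrm B}(p)$ be the median of $\tb$. Then for every $\epsilon>0$ and all sufficiently small $p$, the relaxation time at density $p^{1-\epsilon}$ is at most $T_{\mathrm B}(p)$.
\end{conjecture}

For $r=2$ the exponents can differ. In the plane their ratio is at most $2$, and we do not know how large it can be in higher dimensions.

{\bf Sharper results for resistance $d$.} In the plane the logarithmic corrections are known for both processes~\cite{BDMS,HMa,Har}. It seems likely that for $d\geq3$ the term $p^{-\alpha+o(1)}$ in Theorem~\ref{th:exponent} is always $\Theta(p^{-\alpha})$ or $\Theta(p^{-\alpha}(\log(1/p))^2)$, and that the two processes always fall into the same case.

{\bf Subcritical families.} Here the natural question is how $\Trel$ diverges as $p$ decreases to the value at which it becomes infinite. Our method does not address this.

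\end{document}
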